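\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\newcommand{\vep}{\varepsilon}
\newcommand{\sd}{\mathscr D}
\newcommand{\sg}{\mathscr G}
\newcommand{\so}{\mathscr O}

\begin{document}
\title[Swiss cheeses, synthesis, and weak amenability]{Sharp Swiss cheeses, spectral synthesis, and weak amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Izzo constructed a Swiss cheese $K$ for which $R(K)$ is nontrivial and strongly regular. We determine how far this theorem can be strengthened in three directions. Numbers $r_k$ with sum less than $1$ and a polynomial lower bound are the radii of such a Swiss cheese if and only if $\sum r_k\log(1/r_k)=\infty$. Strong regularity cannot be improved to spectral synthesis, because no nontrivial uniform algebra has spectral synthesis. Finally, no nontrivial $R(K)$ is weakly amenable, but every strongly regular $R(K)$ has a strongly regular, weakly amenable extension that is nontrivial when $R(K)$ is. In particular, nontrivial weakly amenable uniform algebras exist.
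\end{abstract}

\maketitle

\section{Introduction}

Izzo \cite[Theorem~1.2]{I1} proved that one can remove from the closed unit disc $\ol\D$ a sequence of open discs, with the sum of the radii as small as desired, so as to leave a set $K$ for which $R(K)$ is nontrivial and strongly regular. We ask how small the discs can be, whether strong regularity can be replaced by spectral synthesis, and whether weak amenability can be added. (Definitions are collected in Section~\ref{notation}.) Our first result gives the threshold for the size of the discs.

\begin{theorem}\label{radii}
Let $\{r_k\}$ be positive numbers with $\sum r_k<1$, and suppose that $r_k\geq ck^{-N}$ for some $c>0$, some $N\in\Z_+$, and all $k$. The following are equivalent.
\begin{enumerate}
\item[(a)] There are open discs $D_k$ of radius $r_k$ such that, for $K=\ol\D\sm\bigcup D_k$, the algebra $R(K)$ is nontrivial and strongly regular.
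\item[(b)] $\sum r_k\log(1/r_k)=\infty$.
\end{enumerate}
The implication from {\rm(a)} to {\rm(b)} holds without the lower bound on $r_k$.
\end{theorem}

For instance, radii $c\,k^{-1}(\log(k+1))^{-\beta}$, with $\beta>1$ and $c$ small, can be used exactly when $\beta\leq 2$. We do not characterize the usable sequences that have no polynomial lower bound. No such restriction enters the next statement, whose case $\psi(t)=t$ is Izzo's theorem.

\begin{corollary}\label{gauge}
Let $\psi$ be a positive function on $(0,1)$ with $\psi(t)=o(t\log(1/t))$ as $t\to0$, and let $0<\vep<1$. There are open discs $D_k$, whose radii satisfy $\sum r_k<\vep$ and $\sum\psi(r_k)<\vep$, such that $R(\ol\D\sm\bigcup D_k)$ is nontrivial and strongly regular. For $\psi(t)=t\log(1/t)$ there are no such discs.
\end{corollary}

The question settled by Izzo goes back to Wilken \cite{Wilken}. Earlier, McKissick \cite{McK} had found a nontrivial normal $R(K)$, Wermer \cite{W} a nontrivial $R(K)$ with no nonzero bounded point derivations, and Feinstein \cite{F1} a nontrivial strongly regular uniform algebra. More recently, Feinstein and Izzo \cite{FI1} proved the conjecture made in \cite{I1} about the least power of $M_x$ contained in $\ol{J_x}$.

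Strong regularity says that points are sets of synthesis. The natural goal beyond it is synthesis for all closed sets. The following question is recorded as open by Feinstein and Somerset \cite{FS1,FS2}, and again in \cite{BIRS}.

\begin{question}
Does some nontrivial uniform algebra have spectral synthesis?
\end{question}

It is shown in \cite{FS1} that synthesis can fail in a strongly regular uniform algebra all of whose maximal ideals have bounded approximate identities. We show that it always fails. This is an analogue for uniform algebras of Malliavin's theorem on group algebras \cite{Mall}.

\begin{theorem}\label{synthesis}
Every nontrivial uniform algebra $A$ contains a function $f$ such that
\[
\ol{fA}\supsetneq\ol{f^2A}\supsetneq\ol{f^3A}\supsetneq\cdots.
\]
Consequently, a uniform algebra on $X$ has spectral synthesis if and only if it is $C(X)$.
\end{theorem}

Ditkin's condition lies between strong regularity and spectral synthesis. The same method shows that it can hold only at generalized peak points.

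\begin{theorem}\label{ditkin}
Let $A$ be a uniform algebra on $X$, and let $x\in X$. If $f\in\ol{fM_x}$ for every $f\in M_x$, then $x$ is a generalized peak point.
\end{theorem}

Since $M_x$ has a bounded approximate identity at every generalized peak point \cite[Theorem~4.3.5]{D}, every Ditkin uniform algebra is a strong Ditkin algebra. Also, by Bishop's criterion \cite[Theorem~3.3.3]{B}, a nontrivial $R(K)$ has nonpeak points, so Izzo's algebra is strongly regular but not Ditkin. This decides the two implications among these conditions that are left open in \cite[Section~3.2]{FH}.

We turn to weak amenability. Feinstein and Heath \cite[Section~5]{FH} asked the following, which is also left open in \cite{I1} and \cite{BIRS}.

\begin{question}
Is some nontrivial uniform algebra weakly amenable? Is some nontrivial $R(K)$ weakly amenable?
\end{question}

The answers are yes and no, respectively.

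\begin{theorem}\label{amenable}
Let $K\subset\C$ be compact, with $R(K)$ strongly regular. There are a compact metrizable space $X$, a continuous surjection $\pi:X\to K$, and a strongly regular, logmodular, weakly amenable uniform algebra $A$ on $X$ such that
\[
\{\phi\in C(K):\phi\circ\pi\in A\}=R(K).
\]
In particular, there is a nontrivial uniform algebra that is strongly regular and weakly amenable.
\end{theorem}

\begin{theorem}\label{planar}
If $K\subset\C$ is compact and $R(K)$ is weakly amenable, then $R(K)=C(K)$.
\end{theorem}

Particular sets $K$ for which $R(K)$ has no nonzero bounded point derivations, but is not weakly amenable, were constructed in \cite{F2} and, with strong regularity, in \cite{I1}. Theorem~\ref{planar} shows that no special construction is needed to defeat weak amenability. Altogether, a nontrivial $R(K)$ can be strongly regular, but it cannot be Ditkin, have spectral synthesis, or be weakly amenable.

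We now indicate the methods. Theorem~\ref{radii} follows the two-step plan of \cite{I1}: one family of discs puts a power of $M_x$ inside $\ol{J_x}$, and another removes the bounded point derivations. Allowing a high power makes the first family very small, so the threshold is set by the second. For Theorems~\ref{synthesis} and~\ref{ditkin}, we alter a function and a measure together until the measure gives almost no mass to the set where the function is small. Each alteration comes from a weighted dual extremal problem.

For Theorem~\ref{amenable} we use Cole's root extensions \cite{Cole}, adjoining square roots of invertible elements only. These roots turn a derivation on $A$ into a bounded operator on all of $C(X)$, and we show that this operator is a first-order differential operator, which forces it to vanish. The algebra is logmodular on its maximal ideal space. Nontrivial algebras with this property, indeed Dirichlet ones, were constructed by Izzo \cite{I2}; see also \cite{FI2} for related logmodular algebras.

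Section~\ref{notation} fixes the terminology. Theorem~\ref{radii} and its corollary are proved in Section~\ref{sec-radii}, and Theorems~\ref{synthesis} and~\ref{ditkin} in Section~\ref{sec-synthesis}. Section~\ref{sec-criterion} gives a criterion for weak amenability, which is applied in Section~\ref{sec-example} to prove Theorem~\ref{amenable}. Section~\ref{sec-planar} contains the proof of Theorem~\ref{planar}.

\section{Terminology and Notation}\label{notation}

Compact spaces are Hausdorff, and measures are finite regular complex Borel measures. The symbol $\|\cdot\|$ denotes the supremum norm of a function or the total variation of a measure. We write $\mu\perp B$ if $\mu$ annihilates $B$, and $\mu|E$ for the restriction of $\mu$ to $E$. The open disc with center $a$ and radius $r$ is $D(a,r)$, and $\D=D(0,1)$. The letter $C$ denotes a constant that may change from line to line.

A \emph{uniform algebra} on a compact space $X$ is a closed, point-separating subalgebra $A$ of $C(X)$ containing the constants. It is \emph{nontrivial} if $A\ne C(X)$, and \emph{natural} if its maximal ideal space is $X$. It is \emph{normal} if for any disjoint closed subsets of $X$ some member of $A$ is $0$ on the first and $1$ on the second. It is \emph{logmodular} if $\{\log|F|:F\in A^{-1}\}$ is dense in $C_\R(X)$, where $A^{-1}$ is the group of invertible elements. It has \emph{spectral synthesis} if every proper closed ideal is an intersection of maximal ideals.

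For $x\in X$, the ideal $M_x$ consists of the members of $A$ that vanish at $x$, and $J_x$ of those that vanish near $x$. The algebra is \emph{strongly regular} if $\ol{J_x}=M_x$ for all $x$. Such an algebra is natural and normal \cite{Wilken}. It is \emph{Ditkin} if $f\in\ol{fJ_x}$ for all $x$ and all $f\in M_x$. It is \emph{strong Ditkin} if it is strongly regular and every $M_x$ has a bounded approximate identity. The point $x$ is a \emph{generalized peak point} if $\{x\}$ is an intersection of peak sets. This holds exactly when the point mass at $x$ is the only positive measure on $X$ representing evaluation at $x$ \cite[Sections~2.2--2.3]{B}. For metrizable $X$ these points are the peak points.

A \emph{module} is a unital commutative Banach $A$-bimodule $M$ with $\|fm\|\leq\|f\|\|m\|$. A \emph{derivation} is a linear map $\sd:A\to M$ with $\sd(fg)=f\sd g+g\sd f$. The algebra $A$ is \emph{weakly amenable} if every bounded derivation into a module is zero. It is equivalent to require this only for the module $A^*$, or for all commutative Banach bimodules \cite[Theorem~1.5]{BCD}.

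For compact $K\subset\C$, we write $R_0(K)$ for the rational functions with poles off $K$, and $R(K)$ for their closure in $C(K)$. If $K=\ol\D\sm\bigcup D_k$ and the radii of the open discs $D_k$ have sum less than $1$, then $R(K)$ is nontrivial \cite[Lemma~24.1]{S}. The Cauchy transform $\hat\mu(z)=\int(\zeta-z)^{-1}d\mu(\zeta)$ of a compactly supported planar measure converges absolutely almost everywhere, and it vanishes almost everywhere only if $\mu=0$ \cite[Section~II.8]{G}.

\section{The radii of a strongly regular Swiss cheese}\label{sec-radii}

We construct the two families of discs in turn and then combine them. The first family comes from a series of simple fractions that vanishes on a disc. Such series are classical and underlie McKissick's construction \cite{McK}. We obtain ours from a product of the kind used by K\"orner \cite{Ko}.

\begin{lemma}\label{series}
There are complex numbers $p_j$ and $c_j$ such that $1<|p_j|\leq2$, $\sum|c_j|j^s<\infty$ for every $s>0$, and
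\[
1+\sum_{j=1}^\infty\frac{c_j}{z-p_j}=0\qquad(z\in\D).
\]
\end{lemma}

\begin{proof}
Set $\rho_n=2^{1/n}$, $q_n=n(n+1)^2$, and $g_n(z)=(1-(\rho_n/z)^{q_n})^{-1}$. The function $g_n$ has $q_n$ simple poles, all on $|z|=\rho_n$, and its residue at a pole $p$ is $p/q_n$. For such a $p$,
\[
|\rho_l/p|^{q_l}\geq2^{l+1}\quad(l<n),\qquad |\rho_l/p|^{q_l}\leq2^{-l-1}\quad(l>n).
\]
Thus $|g_l(p)|\leq1/2$ for $l<n$, while $\prod_{l>n}g_l(p)$ converges and has partial products of modulus at most $2$. Hence the residue of $G_m=g_1\cdots g_m$ at $p$ has modulus at most $2^{3-n}/q_n$, and it converges as $m\to\infty$.

List the poles circle by circle as $p_1,p_2,\ldots$, and let $c_j$ be the limiting residues. A pole on the $n$th circle has index at most $4n^4$, so $\sum|c_j|j^s\leq\sum2^{3-n}(4n^4)^s<\infty$. On $\D$ we have $|g_n|\leq1/15$, so $G_m\to0$ there. Since $G_m(\infty)=1$, the required identity follows by dominated convergence in the partial fraction expansion of $G_m$.
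\end{proof}

\begin{proposition}\label{first}
Given $c>0$ and $N\in\Z_+$, there are open discs $D_k$ of radius $ck^{-N}$ with the following property. If $K\subset\ol\D\sm\bigcup D_k$ is compact and $x\in K$, then $(z-x)^{4N}\in\ol{J_x}$ in $R(K)$.
\end{proposition}

\begin{proof}
For each $m\in\Z_+$, cover $\ol\D$ by $4^{m+1}$ open discs of radius $2^{-m}$. List all these discs, in order of increasing $m$, as $D(b_l,\sigma_l)$. Then $l\leq6\sigma_l^{-2}$. Enumerate the pairs $(l,j)$ along diagonals, so that the index $k$ of $(l,j)$ is at most $(l+j)^2\leq(2lj)^2$. Let $D_k$ have center $b_l+\sigma_lp_j$ and radius $ck^{-N}$.

By Lemma~\ref{series}, the series
\[
h_l(z)=1+\sum_j\frac{\sigma_lc_j}{z-b_l-\sigma_lp_j}
\]
converges uniformly on $K$. Its sum belongs to $R(K)$ and vanishes on $K\cap D(b_l,\sigma_l)$. With $C$ independent of $l$, we have $|h_l-1|\leq C\sigma_ll^{2N}\leq C\sigma_l^{1-4N}$ on $K$. We also have $|h_l(z)-1|\leq C\sigma_l/|z-b_l|$ when $|z-b_l|\geq4\sigma_l$.

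Suppose that $x\in D(b_l,\sigma_l)$. Using the first estimate where $|z-b_l|<4\sigma_l$ and the second elsewhere gives
\[
\|(z-x)^{4N}(h_l-1)\|\leq C\sigma_l.
\]
Since $h_l\in J_x$ and $\sigma_l$ can be taken arbitrarily small, the proposition follows.
\end{proof}

The second family is placed on square lattices, as in Wermer's construction \cite{W}. Because the radii are prescribed, many lattices must be used at once.

\begin{proposition}\label{second}
Suppose that $r_k>0$, $\sum r_k<1$, and $\sum r_k\log(1/r_k)=\infty$. There are open discs $D_k$ of radius $r_k$ with the following property. If $K\subset\ol\D\sm\bigcup D_k$ is compact and $x\in K$, then $z-x\in\ol{(z-x)^2R(K)}$.
\end{proposition}

\begin{proof}
Let $m_n$ be the number of $k$ with $4^{-n}\leq r_k<4^{1-n}$, and set $\eta_n=4^{-n}m_n$. Then $\sum\eta_n<1$ and $\sum n\eta_n=\infty$. The latter series still diverges if we keep only the large $n$ for which $\eta_n\geq n^{-3}$. From now on, $n$ and $m$ range over these indices.

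Let $\delta_n$ be the power of $2$ with $8m_n^{-1/2}\leq\delta_n<16m_n^{-1/2}$. Then
\[
8\cdot2^{-n}\leq\delta_n\leq16n^{3/2}2^{-n},\qquad \eta_n/256\leq4^{-n}\delta_n^{-2}\leq\eta_n/64.
\]
Let $\Lambda_n$ be the set of points of $2^{-n}+\delta_n(\Z+i\Z)$ of modulus at most $2$. It has at most $(4/\delta_n+1)^2\leq m_n$ points. At each of them center one of the discs with $4^{-n}\leq r_k<4^{1-n}$, and place the unused discs anywhere. Comparison with integrals gives, for $z\in\ol\D$,
\begin{gather}
\sum_{a\in\Lambda_n,\ |z-a|\geq\delta_n/2}\frac{4^{-n}}{|z-a|}\leq C\eta_n,\label{lat1}\\
C^{-1}n\eta_n\leq\sum_{a\in\Lambda_n,\ |z-a|\geq\delta_n/2}\frac{4^{-n}}{|z-a|^2}\leq Cn\eta_n.\label{lat2}
\end{gather}
For each $n$, at most one point of $\Lambda_n$ is omitted from these sums.

Fix $K$ and $x$. Suppose, for a contradiction, that $|f'(x)|\leq B\|f\|$ for all $f\in R_0(K)$. Taking $f=4^{-n}/(z-a)$ shows that $|x-a|\geq B^{-1/2}2^{-n}$ for $a\in\Lambda_n$. Allowing constants to depend on $B$, we get from \eqref{lat2} that
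\begin{equation}\label{lat3}
\sum_{a\in\Lambda_n}|x-a|^{-2}\leq Cn4^n.
\end{equation}
Discard finitely many more indices so that $4\cdot3^{-n}\leq B^{-1/2}2^{-n}$ for all that remain.

Let $\Lambda_n'$ consist of the $a\in\Lambda_n$ such that $|a-b|\geq2\cdot3^{-m}$ for all $m<n$ and all $b\in\Lambda_m$. The discs $D(a,3^{-n})$, for all $n$ and all $a\in\Lambda_n'$, are pairwise disjoint. A point $z\in K$ thus lies in at most one of them, and the corresponding term $4^{-n}/|z-a|$ is at most $1$. By \eqref{lat1},
\[
\sum_n\sum_{a\in\Lambda_n'}\frac{4^{-n}}{|z-a|}\leq1+\sum_n\bigl((3/4)^n+C\eta_n\bigr)\leq C\qquad(z\in K).
\]
Applying our supposition to finite sums of the functions $4^{-n}/(z-a)$, with suitable unimodular coefficients, we obtain
\begin{equation}\label{lat4}
\sum_n\sum_{a\in\Lambda_n'}4^{-n}|x-a|^{-2}<\infty.
\end{equation}

Next we estimate the contribution of the remaining points. Fix $m$ and $b\in\Lambda_m$, and consider the $a\in\Lambda_n$ with $n>m$ and $|a-b|<2\cdot3^{-m}$. They satisfy $|x-a|\geq|x-b|/2$. The real parts of $a$ and $b$ are odd and even multiples of $2^{-n}$, respectively, so such $a$ exist only when $2^{-n}<2\cdot3^{-m}$. For each $n$ there are at most $C(9^{-m}\delta_n^{-2}+1)$ of them. The sum of $4^{-n}|x-a|^{-2}$ over all these $n$ and $a$ is therefore at most
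\[
C|x-b|^{-2}\sum_{n:\ 2^{-n}<2\cdot3^{-m}}(9^{-m}\eta_n+4^{-n})\leq C9^{-m}|x-b|^{-2}.
\]
By \eqref{lat3}, summing over $b$ and $m$ gives at most $C\sum m(4/9)^m<\infty$. Hence \eqref{lat4} holds with $\Lambda_n$ in place of $\Lambda_n'$. This contradicts \eqref{lat2}, since $\sum n\eta_n=\infty$.

There are consequently $f_j\in R_0(K)$ with $\|f_j\|\to0$ and $f_j'(x)=1$. The functions $z-x-f_j+f_j(x)$ lie in $(z-x)^2R(K)$ and converge to $z-x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{radii}]
Assume (b). One of the sequences $\{r_{2k}\}$ and $\{r_{2k-1}\}$ satisfies the hypothesis of Proposition~\ref{second}, and we place its discs accordingly. The $k$th term of the other sequence is at least $c2^{-N}k^{-N}$, so its discs can be placed to contain the discs of Proposition~\ref{first} for the constant $c2^{-N}$. The resulting $R(K)$ is nontrivial because $\sum r_k<1$.

Let $x\in K$. Iterating the conclusion of Proposition~\ref{second} gives $z-x\in\ol{(z-x)^{4N}R(K)}$, and Proposition~\ref{first} shows that this ideal lies in $\ol{J_x}$. Since $z-x$ generates $M_x$ as a closed ideal, (a) holds.

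Conversely, suppose that $\sum r_k\log(1/r_k)<\infty$, and let $D_k=D(a_k,r_k)$ be arbitrary. We verify Browder's condition for a bounded point derivation (see \cite{W} and \cite{FI1}). The set $K$ has positive area. The integral of $r_k|x-a_k|^{-2}$ over $\ol\D\sm D(a_k,2r_k)$ is at most $Cr_k(1+\log(1/r_k))$, and the areas of the discs $D(a_k,2r_k)$ are summable. Hence almost every $x\in K$ lies in $\D$ and satisfies
\[
B:=(1-|x|)^{-2}+\sum r_k\operatorname{dist}(x,D_k)^{-2}<\infty.
\]
Fix such an $x$. For $f\in R_0(K)$, apply Cauchy's formula on $\ol\D\sm\bigcup_{k\leq n}D_k$ and let $n\to\infty$. This gives $|f'(x)|\leq B\|f\|$.

Thus $f\mapsto f'(x)$ extends to a bounded functional on $R(K)$ that annihilates $M_x^2$ but not $M_x$. If $R(K)$ were strongly regular, normality would give $J_x\subset M_x^2$, and hence $M_x=\ol{M_x^2}$. So (a) fails.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{gauge}]
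Choose $c>0$ so small that $\sum(ck^{-2}+\psi(ck^{-2}))<\vep/2$. For $j\in\Z_+$, choose $t_j\in(0,1)$ with $t_j+\psi(t_j)\leq2^{-j-2}\vep\,t_j\log(1/t_j)$. Then choose an integer $n_j$ with $1\leq n_jt_j\log(1/t_j)\leq2$. Arrange in nonincreasing order all the numbers $ck^{-2}$ together with $n_j$ copies of each $t_j$. The resulting sequence satisfies $r_k\geq ck^{-2}$, $\sum(r_k+\psi(r_k))<\vep$, and condition (b). Both assertions now follow from Theorem~\ref{radii}.
\end{proof}

\section{The failure of spectral synthesis}\label{sec-synthesis}

In the next two lemmas, $B$ is a closed subalgebra of $C(X)$ that need not contain the constants. The first lemma moves a function away from zero on almost all of a measure, at the price of replacing the measure by another that acts in the same way on $B$.

\begin{lemma}\label{push}
Let $g\in B$, let $\beta$ be a measure on $X$, and let $t,\vep>0$. There are $h\in B$ and a measure $\nu$ such that $\|h\|\leq1$, $\nu-\beta\perp B$, $\|\nu\|\leq2\|\beta\|$, and
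\[
|\nu|\bigl(\{|g+3th|\leq t\}\bigr)<\vep.
\]
\end{lemma}

\begin{proof}
Set $F=\{|g|\leq t\}$. Let $W=1$ on $F$ and $W=\max\{1/2,t/|g|\}$ off $F$. Then $W$ is continuous, and $W<1$ off $F$. Give $C(X)$ the norm $\|u/W\|$, and let
\[
a=\sup\Bigl\{\Bigl|\int u\,d\beta\Bigr|:u\in B,\ |u|\leq W\Bigr\}\leq\|\beta\|.
\]
By the Hahn--Banach and Riesz theorems, there is a measure $\nu$ with $\nu-\beta\perp B$ and $\int W\,d|\nu|=a$. In particular, $\|\nu\|\leq2\|\beta\|$. Choose $u_j\in B$ with $|u_j|\leq W$ and $|\int u_j\,d\nu|\to a$. Then
\begin{equation}\label{extremal}
\int(W-|u_j|)\,d|\nu|\to0.
\end{equation}

The sets $G_k=\{|g|-3tW^k\leq t\}\sm F$ decrease to the empty set. Fix $k$ with $|\nu|(G_k)<\vep/2$. By \eqref{extremal}, we can then fix $j$ such that $h=u_j^k$ satisfies $|\nu|(F\cap\{|h|\leq2/3\})<\vep/2$. On the rest of $F$ we have $|g+3th|\geq3t|h|-|g|>t$. Off $F\cup G_k$ we have $|g+3th|\geq|g|-3tW^k>t$.
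\end{proof}

\begin{lemma}\label{iterate}
Let $g\in B$, let $\beta$ be a measure on $X$, and let $t>0$. There are $f\in B$ and a measure $\lambda$ such that
\begin{enumerate}
\item[(i)] $\|f-g\|\leq4t$, $\lambda-\beta\perp B$, and $\|\lambda\|\leq3\|\beta\|$;
\item[(ii)] $\int|f|^{-1}d|\lambda|\leq5\|\beta\|/t$;
\item[(iii)] $\int|f|^{-p}d|\lambda|<\infty$ for every $p>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\beta\neq0$. For $n\geq0$, set $t_n=8^{-n}t$ and $\vep_n=64^{-n^2}\|\beta\|$. Start with $f_0=g$ and $\beta_0=\beta$. Given $f_n$ and $\beta_n$ with $\|\beta_n\|\leq\vep_n$, apply Lemma~\ref{push} to $f_n,\beta_n,t_n,\vep_{n+1}$ to obtain $h_n$ and $\nu_n$. Set
\[
f_{n+1}=f_n+3t_nh_n,\qquad \beta_{n+1}=\nu_n|\{|f_{n+1}|\leq t_n\},\qquad\lambda_n=\nu_n-\beta_{n+1}.
\]
Then $\|\beta_{n+1}\|\leq\vep_{n+1}$, $\|\lambda_n\|\leq2\vep_n$, and $\lambda_n+\beta_{n+1}-\beta_n\perp B$. Hence $f=\lim f_n$ and $\lambda=\sum_{n\geq0}\lambda_n$ satisfy (i).

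Since $\|f-f_{n+1}\|\leq3t_n/7$, we have $|f|\geq t_n/2$ almost everywhere with respect to $|\lambda_n|$. Therefore
\[
\int|f|^{-p}d|\lambda|\leq\sum_{n\geq0}2\vep_n(2/t_n)^p=2^{p+1}t^{-p}\|\beta\|\sum_{n\geq0}64^{-n^2}8^{np}.
\]
This gives (ii) and (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{synthesis}]
By the Stone--Weierstrass theorem, some $g_0\in A$ has $\ol{g_0}\notin A$. Choose $\mu_0\perp A$ with $\int\ol{g_0}\,d\mu_0\neq0$. The image of $\mu_0$ under $g_0$ is then a nonzero planar measure. By the properties of the Cauchy transform, applied to the images of $\mu_0$ and $|\mu_0|$, there is $w\in\C$ such that $g=g_0-w$ satisfies
\[
\int|g|^{-1}d|\mu_0|<\infty,\qquad\int g^{-1}d\mu_0\neq0.
\]
For $t>0$, set $E_t=\{|g|\leq8t\}$ and $\beta_t=\mu_0|E_t$. Note that
\[
\|\beta_t\|/t\leq8\int_{E_t}|g|^{-1}d|\mu_0|\to0\qquad(t\to0).
\]

Apply Lemma~\ref{iterate} with $B=A$ to $g,\beta_t,t$, obtaining $f_t$ and $\lambda_t$. The measure $\mu_t=\mu_0-\beta_t+\lambda_t$ annihilates $A$. Off $E_t$ we have $|f_t|\geq|g|/2\geq4t$, so every negative power of $|f_t|$ is integrable with respect to $|\mu_t|$. By (ii) and dominated convergence,
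\[
\int f_t^{-1}d\mu_t=\int_{X\sm E_t}f_t^{-1}d\mu_0+\int f_t^{-1}d\lambda_t\longrightarrow\int g^{-1}d\mu_0\qquad(t\to0).
\]
Fix $t$ for which the left side is nonzero, and write $f=f_t$ and $\mu=\mu_t$. For each $n$, the measure $f^{-n-1}\mu$ annihilates $f^{n+1}A$ but not $f^n$. Hence the ideals $\ol{f^nA}$ decrease strictly.

Every maximal ideal containing $f^2$ contains $f$, so $\ol{f^2A}$ is not an intersection of maximal ideals. That $C(X)$ has spectral synthesis is classical.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ditkin}]
Suppose that $x$ is not a generalized peak point. Take a representing measure for $x$ other than the point mass, remove its atom at $x$, and normalize. This gives a probability measure $m\perp M_x$ with $m(\{x\})=0$.

Choose a compact set $Y\subset X\sm\{x\}$ with $m(Y)>3/4$, and functions $g_1,\ldots,g_l\in M_x$ with no common zero on $Y$. For each $y\in Y$, the polynomial $\sum\zeta^jg_j(y)$ has only finitely many zeros $\zeta$. By Fubini's theorem, there is a $\zeta$ for which $g=\sum\zeta^jg_j$ is nonzero $m$-almost everywhere on $Y$. Thus for some $t>0$ the measure $\beta=m|\{|g|\leq8t\}$ has $\|\beta\|<1/4$.

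Apply Lemma~\ref{iterate} with $B=M_x$, and set $\mu=m-\beta+\lambda$. Then $f\in M_x$, $\mu\perp M_x$, and $|\mu(X)|\geq1-4\|\beta\|>0$. As in the preceding proof, $\int|f|^{-1}d|\mu|<\infty$. The measure $f^{-1}\mu$ annihilates $fM_x$ but not $f$, contrary to the hypothesis.
\end{proof}

\section{A criterion for weak amenability}\label{sec-criterion}

Say that a compact set $S\subset\C$ has \emph{property} (H) if the following holds: whenever $V\in L^1(\C)$ vanishes almost everywhere off $S$ and its distributional Laplacian is a measure, $V=0$. This is a dual form of the classical condition for uniform harmonic approximation on $S$. The goal of this section is the following result.

\begin{theorem}\label{criterion}
Let $A$ be a natural uniform algebra on $X$. Suppose that every invertible element of $A$ has a square root in $A$, and that
\[
\sg=\{f\in A:f(X)\text{ has property {\rm(H)}}\}
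\]
is dense in $A$. Then $A$ is logmodular and weakly amenable.
\end{theorem}

We first record what we need about property (H). Write $\partial$ and $\bar\partial$ for the Wirtinger derivatives. For a compactly supported planar measure $\sigma$, set
\[
U_\sigma(a)=\int\log|w-a|^2\,d\sigma(w).
\]
The function $U_\sigma$ and its first derivatives are locally integrable, and $\partial\bar\partial U_\sigma=\pi\sigma$.

\begin{lemma}\label{H}
\begin{enumerate}
\item[(a)] If $S$ has {\rm(H)}, then the functions $q^{-1}\log|r|^2$, where $q\in\Z_+$ and $r$ is rational with no zeros or poles on $S$, are dense in $C_\R(S)$.
\item[(b)] Property {\rm(H)} passes to compact subsets and to finite unions. If $S$ has {\rm(H)} and $u$ is holomorphic near $S$, then $u(S)$ has {\rm(H)}.
\item[(c)] If $R(K)$ is normal, then $K$ has {\rm(H)}.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) These functions form a vector space over the rationals, so their closure is a real subspace. If a measure $\sigma$ on $S$ annihilates them, then $U_\sigma=0$ off $S$. Hence $U_\sigma=0$, and $\sigma=0$.

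(b) The assertion about subsets is clear. If $\Delta V$ is a measure, then $\nabla V$ is locally integrable, so $\Delta(\chi V)$ is a measure for every test function $\chi$. Suppose that $S_1$ and $S_2$ have (H) and that $V$ vanishes off $S_1\cup S_2$. Then $\chi V=0$ for every $\chi$ supported off $S_1$. Thus $V$ vanishes off $S_1$, and so $V=0$.

If $u$ is univalent near $S$, the last assertion follows by considering $V\circ u$, whose Laplacian is the image of $\Delta V$ under $u^{-1}$. In general, the set $Z=\{u(s):s\in S,\ u'(s)=0\}$ is finite. If $Q$ is a closed disc missing $Z$, then $u(S)\cap Q$ is a finite union of univalent images of compact subsets of $S$, so it has (H). Consequently, if $V$ vanishes off $u(S)$ and $\Delta V$ is a measure, then $\chi V=0$ for every $\chi$ supported in such a disc. Hence $V=0$.

(c) Let $V$ be as in the definition of (H); we may take $V$ real. Kato's inequality gives $\Delta|V|\geq-|\Delta V|$. (For mollifications $V_\vep$ one has $\Delta(V_\vep^2+\vep)^{1/2}\geq-|\Delta V_\vep|$; let $\vep\to0$.) Thus $\sigma=\Delta|V|$ is a real measure supported on $K$, and $\sigma(K)=0$.

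For $f\in R_0(K)$ and $\alpha>0$, the function $|f|^\alpha$ is continuous and subharmonic near $K$. Mollifying it and integrating by parts gives $\int|f|^\alpha d\sigma\geq0$. This inequality extends to $f\in R(K)$, and letting $\alpha\to0$ yields $\sigma(\{f\neq0\})\geq0$.

Given a compact set $E\subset K$ and a relatively open set $G\supset E$, choose $f$ equal to $1$ on $E$ and to $0$ off $G$. We get $\sigma(E)\geq-|\sigma|(G\sm E)$. By regularity, $\sigma\geq0$, and hence $\sigma=0$. So $|V|$ is harmonic with compact support, and $V=0$.
\end{proof}

For the rest of this section, $A$ satisfies the hypotheses of Theorem~\ref{criterion} and $\sd:A\to M$ is a bounded derivation into a module. The next lemma is a quantitative form of the familiar argument that a bounded derivation annihilates an invertible element whose positive and negative powers are bounded.

\begin{lemma}\label{log}
For every $F\in A^{-1}$,
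\[
\|F^{-1}\sd F\|\leq2e^2\|\sd\|\,\bigl\|\log|F|\bigr\|.
\]
\end{lemma}

\begin{proof}
Set $\ell(F)=F^{-1}\sd F$ and $\rho=\|\log|F|\|$. Then $\ell(FG)=\ell(F)+\ell(G)$ and $\|\ell(F)\|\leq e^{2\rho}\|\sd\|$. For $k\in\Z$, apply this estimate to the result of squaring $F$ a total of $k$ times, or of taking $|k|$ successive square roots if $k<0$. We get
\[
2^k\|\ell(F)\|\leq\exp(2^{k+1}\rho)\|\sd\|.
\]
If $\rho>0$, choose $k$ with $1/2<2^k\rho\leq1$. If $\rho=0$, let $k\to\infty$.
\end{proof}

\begin{lemma}\label{extension}
The algebra $A$ is logmodular, and there is a bounded complex-linear map $L:C(X)\to M$ such that
\[
L(\log|F|^2)=F^{-1}\sd F\qquad(F\in A^{-1}).
\]
\end{lemma}

\begin{proof}
The set $\Gamma=\{\log|F|^2:F\in A^{-1}\}$ is an additive group closed under halving, so its closure is a real subspace. Let $\sigma$ be a measure annihilating $\Gamma$. If $f\in\sg$, then naturality and Lemma~\ref{H}(a) show that $\sigma$ annihilates every continuous function of $f$. In particular $\int|f|^2d\sigma=0$, and by density this holds for all $f\in A$.

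By polarization, $\sigma$ annihilates the products $g\ol h$ with $g,h\in A$. These span a dense subspace of $C(X)$, so $\sigma=0$. Thus $\Gamma$ is dense in $C_\R(X)$. By Lemma~\ref{log}, the stated formula defines an additive Lipschitz map on $\Gamma$. It extends to a bounded real-linear map on $C_\R(X)$, which we complexify.
\end{proof}

For $f\in A$ and $\phi\in C(X)$, define
\[
P_f(\phi)=L(f\phi)-fL(\phi).
\]
This is bilinear, and $\|P_f(\phi)\|\leq2\|L\|\|f\|\|\phi\|$. The following lemma expresses $L$ as a first-order operator.

\begin{lemma}\label{chain}
If $f\in\sg$ and $\Phi$ is smooth near $f(X)$, then
\begin{equation}\label{chain-rule}
L(\Phi\circ f)=P_f\bigl((\partial\Phi)\circ f\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\lambda\in M^*$, and define measures $\sigma$ and $\tau$ on $S=f(X)$ by
\[
\int\Psi\,d\sigma=\lambda\bigl(L(\Psi\circ f)\bigr),\qquad\int\Psi\,d\tau=\lambda\bigl(fL(\Psi\circ f)\bigr)\qquad(\Psi\in C(S)).
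\]
For $a\notin S$, Lemma~\ref{extension} gives
\[
U_\sigma(a)=\lambda\bigl((f-a)^{-1}\sd f\bigr),\qquad U_\tau(a)=\lambda\bigl(f(f-a)^{-1}\sd f\bigr).
\]
Hence $V(a)=U_\tau(a)-aU_\sigma(a)-\lambda(\sd f)$ vanishes off $S$. Moreover,
\[
\partial\bar\partial V=\pi(\tau-a\sigma)-\bar\partial U_\sigma
\]
is a measure. By property (H), $V=0$, so $\pi(\tau-a\sigma)=\bar\partial U_\sigma$. Applying $\partial$ gives $\partial(\tau-a\sigma)=\sigma$. Testing this on $\Phi$, we obtain
\[
\int\Phi\,d\sigma=\int a\,\partial\Phi\,d\sigma-\int\partial\Phi\,d\tau.
\]
This is \eqref{chain-rule} with $\lambda$ applied to both sides.
\end{proof}

\begin{lemma}\label{commutator}
For $f,g\in A$ and $\phi\in C(X)$, we have $P_f(g\phi)=gP_f(\phi)$. For each $\phi$, the map $f\mapsto P_f(\phi)$ is a derivation. Also, $P_f(1)=\sd f$.
\end{lemma}

\begin{proof}
Let $f\in\sg$. Taking $\Phi(w)=1$, $\ol w$, and $w^2\ol w$ in \eqref{chain-rule} gives
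\[
L(1)=0,\qquad L(\ol f)=0,\qquad L(f^2\ol f)=2fL(f\ol f).
\]
By continuity these hold for all $f\in A$. Taking $F=e^f$ in Lemma~\ref{extension} gives $L(f+\ol f)=\sd f$. Hence $P_f(1)=L(f)=\sd f$.

Now consider
\[
T(f,g,h)=L(fg\ol h)-fL(g\ol h)-gL(f\ol h).
\]
This is symmetric and bilinear in $(f,g)$ and conjugate-linear in $h$, and $T(f,f,f)=0$ for all $f$. Replace $f$ by $f+\zeta h$ in the last identity and take the coefficient of $\ol\zeta$. We get $T(f,f,h)=0$, and hence $T=0$.

Thus $P_f(g\ol h)=gL(f\ol h)$. It follows that $P_f(g\phi)=gP_f(\phi)$ whenever $\phi=g_1\ol h$ with $g_1,h\in A$. By linearity and density this holds for every $\phi$. Finally,
\[
P_{fg}(\phi)=P_f(g\phi)+fP_g(\phi)=gP_f(\phi)+fP_g(\phi).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
It remains to show that $\sd f=0$ for $f\in\sg$. Set $S=f(X)$, and let $u=\log|r|^2$, where $r$ is rational with no zeros or poles on $S$. Then $\partial u=r'/r$. For $\phi\in C(X)$, Lemma~\ref{commutator} gives
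\[
r(f)^{-1}P_{r(f)}(\phi)=(r'/r)(f)\,P_f(\phi)=P_f\bigl(\phi\cdot(\partial u)\circ f\bigr).
\]
Apply Lemma~\ref{log} to the derivation $g\mapsto P_g(\phi)$, whose norm is at most $2\|L\|\|\phi\|$. We obtain
\[
\bigl\|P_f\bigl(\phi\cdot(\partial u)\circ f\bigr)\bigr\|\leq C\|\phi\|\,\|u\|_S,
\]
where $C$ depends only on $\|L\|$.

Let $\Phi$ be smooth on $\C$. Applying \eqref{chain-rule} to $u\Phi$ gives
\[
P_f\bigl((u\,\partial\Phi)\circ f\bigr)=L\bigl((u\Phi)\circ f\bigr)-P_f\bigl((\Phi\,\partial u)\circ f\bigr).
\]
Therefore
\begin{equation}\label{final}
\bigl\|P_f\bigl((u\,\partial\Phi)\circ f\bigr)\bigr\|\leq C\|u\|_S\|\Phi\|_S.
\end{equation}
No derivative of $u$ occurs in \eqref{final}. By homogeneity and Lemma~\ref{H}(a), it holds for every $u\in C_\R(S)$. After doubling $C$, it holds for every $u\in C(S)$.

Take $\Phi(w)=\exp(in\operatorname{Re}w)$ and $u=\ol\Phi$. Then $u\,\partial\Phi=in/2$, so $n\|P_f(1)\|\leq2C$ for all $n\in\Z_+$. Hence $\sd f=P_f(1)=0$.
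\end{proof}

\section{Strong regularity with weak amenability}\label{sec-example}

We now build an algebra to which Theorem~\ref{criterion} applies. We begin with a single step of Cole's construction \cite{Cole}.

Let $B$ be a uniform algebra on $Y$, and let $u\in B^{-1}$. The space
\[
Y'=\{(y,w)\in Y\times\C:w^2=u(y)\}
\]
is a two-sheeted covering of $Y$. We regard functions on $Y$ as functions on $Y'$ and set $B'=\{a+bw:a,b\in B\}$. The averages of $f=a+bw$ and of $f/w$ over the fibers are $a$ and $b$, respectively. So $B'$ is closed, and it is a uniform algebra on $Y'$. Moreover, averaging over the fibers maps $B'$ into $B$.

\begin{lemma}\label{root}
If $B$ is strongly regular, then so is $B'$.
\end{lemma}

\begin{proof}
Let $x=(y,w_0)\in Y'$. Every member of $M_x$ has the form $a+b(w-w_0)$ with $a,b\in B$ and $a(y)=0$. By hypothesis $a\in\ol{J_x}$, so it suffices to show that $w-w_0\in\ol{J_x}$.

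Choose $v_j\in B$ converging to $u$, with each $v_j$ equal to $u(y)$ near $y$. For large $j$, the binomial series gives $s_j\in B$ with $s_j^2=v_j/u$, $s_j(y)=1$, and $s_j\to1$. Near $x$ we have $(ws_j)^2=w_0^2\neq0$, and $ws_j$ takes the value $w_0$ at $x$. Hence $ws_j-w_0\in J_x$, and these functions converge to $w-w_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{amenable}]
Set $A_0=R(K)$ and $X_0=K$. We obtain $(A_{n+1},X_{n+1})$ from $(A_n,X_n)$ by the step above, using elements $u_n\in A_n^{-1}$ chosen as follows.

Let $\pi_n:X_n\to K$ be the projection. Let $\so_n$ be the algebra of those $f\in A_n$ that, near each point of $X_n$, have the form $g\circ\pi_n$ with $g$ holomorphic on an open subset of $\C$. Then $\so_0$ is dense in $A_0$. If $\so_n$ is dense in $A_n$ and $u_n\in\so_n$, then the new square root belongs to $\so_{n+1}$, because $u_n$ has no zeros. Hence $\so_{n+1}$ is dense in $A_{n+1}$.

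Each $A_n$ is separable. Once $A_n$ is defined, choose a countable set $\mathscr F_n\subset\so_n\cap A_n^{-1}$ that is dense in $A_n^{-1}$. By a diagonal enumeration, choose $u_n\in\mathscr F_0\cup\cdots\cup\mathscr F_n$ in such a way that every member of every $\mathscr F_m$ is eventually used.

Let $X$ be the inverse limit of the spaces $X_n$. It is compact and metrizable, and it maps onto each $X_n$. Let $\pi:X\to K$ be the projection, and let $A$ be the closure of $\bigcup A_n$ in $C(X)$.

By Lemma~\ref{root}, every $A_n$ is strongly regular. A function in $A$ vanishing at $x\in X$ can be approximated by members of $\bigcup A_n$ vanishing at $x$, and these by functions vanishing near $x$. Thus $A$ is strongly regular. In particular, $A$ and all the $A_n$ are natural.

Let $F\in A^{-1}$. A sufficiently close approximation to $F$ in some $A_m$ has no zeros, so it is invertible in $A_m$. Hence there is $u\in\mathscr F_m$ with $\|F/u-1\|<1$. Both $u$ and $F/u$ have square roots in $A$, and therefore so does $F$.

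Let $f\in\so_n$. By compactness, $f(X)$ is a finite union of sets $g(S)$, where $S\subset K$ is compact and $g$ is holomorphic near $S$. Since $R(K)$ is normal, Lemma~\ref{H} shows that $f(X)$ has property (H). As $\bigcup\so_n$ is dense in $A$, Theorem~\ref{criterion} shows that $A$ is logmodular and weakly amenable.

Finally, averaging over the fibers of $\pi_n$ is a contraction from $C(X_n)$ to $C(K)$. It maps $A_n$ into $R(K)$ and sends $\phi\circ\pi_n$ to $\phi$. Thus $\operatorname{dist}(\phi\circ\pi,A)\geq\operatorname{dist}(\phi,R(K))$ for every $\phi\in C(K)$, which proves the displayed equality in the theorem. Taking $K$ from Theorem~\ref{radii} makes $A$ nontrivial.
\end{proof}

\section{Weak amenability of $R(K)$}\label{sec-planar}

We use two classical results. The first is the Calder\'on--Zygmund theorem for the Beurling transform (see \cite[Chapter~20]{Mat}). For a planar measure $\nu$, the limit
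\[
\mathscr B\nu(z)=\lim_{\vep\to0}\int_{|\zeta-z|>\vep}\frac{d\nu(\zeta)}{(\zeta-z)^2}
\]
exists almost everywhere, and $\{|\mathscr B\nu|>s\}$ has area at most $C\|\nu\|/s$.

The second is Nikishin's theorem (see \cite[Section~VI.2]{GR}). Let $T$ be a linear map, continuous in measure, from an $L^2$ space into the measurable functions on a finite measure space $(\Omega,m)$. Then for each $\vep>0$ there are a set $E$ with $m(\Omega\sm E)<\vep$ and a constant $C$ such that
\[
m(E\cap\{|Tg|>s\})\leq C\|g\|_2^2/s^2\qquad\text{for all $g$ and all $s>0$.}
\]
In particular, $T$ is bounded into $L^1(E)$.

\begin{proof}[Proof of Theorem~\ref{planar}]
Suppose that $R(K)\neq C(K)$, and let $\mu\neq0$ be a measure on $K$ annihilating $R(K)$. Then $\hat\mu=0$ off $K$, so $\hat\mu\neq0$ on a subset of $K$ of positive area.

Given $f\in R_0(K)$ and $z\in K$, write
\[
f(\zeta)=f(z)+f'(z)(\zeta-z)+(\zeta-z)^2q(\zeta),
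\]
where $q\in R_0(K)$. Since $\int q\,d\mu=0$, we get
\begin{equation}\label{beurling}
\mathscr B(f\mu)(z)=f(z)\mathscr B\mu(z)+f'(z)\hat\mu(z)
\end{equation}
whenever $\hat\mu(z)$ converges absolutely and $\mathscr B\mu(z)$ exists. Thus \eqref{beurling} holds almost everywhere on $K$.

By the weak type estimate, $g\mapsto\mathscr B(g\mu)$ is continuous in measure from $L^2(|\mu|)$ to the measurable functions on $K$. Nikishin's theorem gives a set $E\subset K\cap\{\hat\mu\neq0\}$ of positive area such that this map is bounded into $L^1(E)$. Shrinking $E$, we may assume that $\mathscr B\mu$ and $1/\hat\mu$ are bounded on $E$. Then \eqref{beurling} yields
\[
\|f'\|_{L^1(E)}\leq C\|f\|\qquad(f\in R_0(K)).
\]
So $f\mapsto f'|E$ extends to a bounded derivation from $R(K)$ into the module $L^1(E)$. It sends $z$ to $1$, and hence $R(K)$ is not weakly amenable.
\end{proof}

\end{document}
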